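\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\DMfd}{\mathbf{DMfd}}
\newcommand{\DOrb}{\mathbf{DOrb}}
\newcommand{\Corr}{\mathbf{Corr}}
\newcommand{\Gpd}{\mathbf{Gpd}}
\newcommand{\Mack}{\mathbf{Mack}}
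\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Bd}{\operatorname{Bd}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\mov}{\mathrm{mov}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{On the Universal Property of Virtual Fundamental Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carchedi and Steffens characterized the $\infty$-category of derived manifolds by a universal property. We prove a universal property for the enumerative theory which derived manifolds are meant to support. Orbifolds and framed derived correspondences between them form a symmetric monoidal $\infty$-category. We show that a homotopy invariant functor satisfying descent, from this $\infty$-category to a stable one, is the same thing as an additive functor on spans of finite groupoids. Thus every coherent rule for counting the points $B\Gamma$ extends in exactly one way to a coherent theory of virtual fundamental chains. We deduce that a multiplicative theory with values in the chains on homotopy types exists only if Tate constructions vanish in the coefficients, and that such theories are then classified by $\bE_\infty$-orientations. In particular, rational virtual fundamental chains for oriented derived orbifolds exist and are unique up to a contractible space of choices, and stably complex derived orbifolds carry canonical coherent $K(n)$-local and $T(n)$-local ones.
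\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One enlarges the category of manifolds to that of derived manifolds in order to count non-transverse intersections. Spivak \cite{Sp} showed that a compact quasi-smooth derived manifold has a fundamental class in bordism, and that these classes multiply under derived intersection. Carchedi and Steffens \cite{CS} then settled what a derived manifold is: the $\infty$-category $\DMfd$ arises from manifolds by freely adjoining finite limits and retracts while keeping transverse pullbacks. Solution spaces of elliptic equations are now known to be locally of this kind \cite{St2,P4}. When the solutions have finite automorphism groups, one obtains derived orbifolds.

To our knowledge there has been no comparable characterization of the counting itself. Virtual fundamental classes have been constructed in rational homology \cite{FO,P1} and in Morava $K$-theory \cite{AMS}. Applications need more than classes. Moduli spaces act as correspondences, and one wants operations on chains which respect composition and products up to coherent homotopy. Such coherences have been built by hand for particular diagrams of moduli spaces \cite{P1,AB1}, and Pardon \cite{P4} sets the theory of virtual cycles aside as a problem separate from representability.

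In this paper we classify all coherent theories of virtual fundamental chains for proper correspondences. Let $\Corr^{\fr}$ be the $\infty$-category whose objects are pairs $(X,\xi)$ of an orbifold and a virtual vector bundle. A morphism $(X,\xi)\to(Y,\eta)$ is a diagram
$$X\xleftarrow{\ f\ }Z\xrightarrow{\ g\ }Y,$$
with $Z$ a quasi-smooth derived orbifold and $f$ proper, together with an identification $\bT_f+g^*\eta\simeq f^*\xi$ in topological $K$-theory. Neither leg has to be representable, and composition is the derived fibre product. A \emph{homology theory} is a functor $H$ from $\Corr^{\fr}$ to a presentable stable $\infty$-category which inverts the projections $Y\times\bR\to Y$ and satisfies descent for open covers. One should think of $H(Y,\eta)$ as the $\eta$-twisted chains on $Y$. The value of $H$ on a correspondence from the point is then the virtual fundamental chain of $Z$. Finite groupoids are orbifolds of dimension zero, so their $\infty$-category of spans $\Span(\Gpd)$ maps to $\Corr^{\fr}$. Our main result (Theorem \ref{thm:main}) is the following.\\

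\textbf{Universal Property 1}: \emph{For every presentable stable $\infty$-category $\sC$, restriction is an equivalence
$$\Fun^{\mathrm{hom}}(\Corr^{\fr},\sC)\xrightarrow{\ \sim\ }\Fun^{\oplus}(\Span(\Gpd),\sC)$$
from homology theories to functors preserving finite sums. If $\sC$ is presentably symmetric monoidal, the same holds for symmetric monoidal functors.}\\

Moduli spaces usually carry an orientation or a stably complex structure rather than a framing. Every such tangential structure $\theta$ has an $\infty$-category $\Corr^\theta$ and a Thom spectrum $M\theta$; in these two cases $M\theta$ is $MSO$ and $MU$. Call a homology theory \emph{Borel} if $H(\pt)_{h\Gamma}\to H(B\Gamma)$ is an equivalence for every finite group $\Gamma$. This says that $H(Y,0)$ is the object of chains on the homotopy type of $Y$. Recall that a presentable stable $\infty$-category is \emph{$1$-semiadditive} if the Tate constructions of all finite groups vanish in it. Theorem \ref{thm:borel} is the following.\\

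\textbf{Universal Property 2}: \emph{Let $\sC$ be stable and presentably symmetric monoidal. The space of symmetric monoidal Borel homology theories $\Corr^\theta\to\sC$ is empty unless $\sC$ is $1$-semiadditive. If it is, this space is equivalent to the space of $\bE_\infty$-algebra maps $M\theta\otimes\one\to\one$ in $\sC$.}\\

\begin{cor}\label{cor:intro}
\begin{enumerate}
\item There is a symmetric monoidal Borel homology theory on oriented correspondences with values in $D(\bQ)$, and it is unique up to a contractible space of choices.
\item For every prime and every $n\geq1$, there is a canonical such theory on stably complex correspondences with values in $K(n)$-local $MU$-modules, and likewise in $T(n)$-local ones.
\item There is no such theory with values in $D(\bZ)$ or $D(\mathbb F_p)$, for any $\theta$.
\end{enumerate}
\end{cor}

Consequently every operad or algebra in oriented correspondences gives an operad or algebra in rational chains, with no choices to make. We do not treat derived orbifolds with corners, and we construct no moduli spaces.

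The closest earlier work is Pardon's Pontryagin--Thom theory for derived orbifolds \cite{P3}, which concerns bordism groups. On homotopy groups, our Theorem \ref{thm:points} is a form of his results and of tom Dieck's splitting, and its proof uses Wasserman's transversality method \cite{Wa}. What is new here is the identification of the whole $\infty$-category, and the classification which follows. Abouzaid and Blumberg \cite{AB2} build stable $\infty$-categories from flow categories of derived orbifolds; we make no comparison with these. The idea of describing a stable homotopy theory by framed derived correspondences comes from motivic homotopy theory \cite{E1,E2}, as does the use of finite correspondences to prove descent. To pass from the first universal property to the second we use Harpaz's universal property of finite spans \cite{Ha}.

\subsection{Organization}
In Section \ref{sec:univ} we define $\Corr^\theta$ and the universal target of a homology theory. In Section \ref{sec:hom} we show that every homology theory has Gysin sequences, and hence is detected on finite groupoids.

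In Section \ref{sec:bord} we study the bordism spectra of derived orbifolds. We prove that they satisfy descent, and that the framed bordism spectrum of a finite groupoid $Y$ is the group completion of the space of finite groupoids over $Y$.

In Section \ref{sec:revisited} we prove the two universal properties. We also show that, for every $\theta$, the universal target is the $\infty$-category of modules over a commutative algebra in spectral Mackey functors on finite groupoids.

\subsection{Conventions}
We follow \cite{HTT,HA}. Manifolds are Hausdorff and second countable. The letter $\sC$ denotes a presentable stable $\infty$-category, and \emph{multiplicative} means symmetric monoidal with presentably symmetric monoidal target. We identify grouplike $\bE_\infty$-monoids with connective spectra.

For a presheaf $F$ of spaces or spectra on manifolds, put $\Pi F=|F(\Delta^\bullet)|$, where $\Delta^n$ is the affine $n$-simplex. For an orbifold $Y$, the space $\Pi Y$ is its homotopy type. We use two facts.
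\begin{itemize}
\item[(S1)] $\Pi$ preserves colimits and finite products, and inverts stalkwise equivalences; see \cite{BNV}.
\item[(S2)] If $F$ is a sheaf of spaces and $T$ is a manifold, then $[T,\Pi F]$ is naturally the set of concordance classes of sections of $F$ over $T$ \cite[Theorem 1.1]{BBP}.
\end{itemize}
Concordances are sections over $T\times\bR$. We take them to be constant outside $[\frac13,\frac23]$, so that they can be concatenated.

\section{The Universal Property}\label{sec:univ}

\subsection{Derived orbifolds}

\begin{dfn}
A \textbf{derived orbifold} is a sheaf of spaces $Z$ on $\DMfd$ which is covered by open substacks $[W/\Gamma]$, with $W$ a derived manifold and $\Gamma$ a finite group, and whose coarse space $|Z|$ is Hausdorff and second countable. It is an \textbf{orbifold} if the $W$ are manifolds. A map is \textbf{proper} if it is proper on coarse spaces.
\end{dfn}

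Derived orbifolds form an $\infty$-category $\DOrb$ with finite limits. We write $\Gamma_z$ for the isotropy group at $z$, and $Z_z$ for the germ of $Z$ at $z$. There is a canonical map $Z_z\to B\Gamma_z$, and it induces an equivalence on spaces of maps to any finite groupoid.

We use the following basic facts; see \cite{St1,Ca}. Every map $f$ has a perfect tangent complex $\bT_f$, compatible with composition and base change. If $\bT_f=0$, then $f$ is \'etale. Taking sections is exact on sheaves of $\cO_Z$-modules, because there are partitions of unity and the isotropy groups are finite. We call $f$ \textbf{quasi-smooth} if $\bT_f$ has amplitude in $[0,1]$.

The following global chart theorem is due to Pardon \cite{P2}. We recall its deduction from his main theorem, in the present model.

\begin{lem}\label{lem:chart}
Let $Z$ be quasi-smooth and let $C\subset|Z|$ be compact. Some open neighbourhood of $C$ is the derived zero locus of a section $s$ of a vector bundle $E$ on an orbifold $U$. One can take $U$ open in $[\rho/G]$, for a representation $\rho$ of a compact Lie group $G$.
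\end{lem}

\begin{proof}
After shrinking $Z$, its isotropy groups have bounded order and $|Z|$ has finite covering dimension. Under these hypotheses, \cite[Theorem 1.1]{P2} provides a complex vector bundle on the underlying topological orbispace on whose fibres the isotropy groups act faithfully. Near $C$ it lifts to a bundle on $Z$. Indeed, it lifts on small charts, and lifts over two open sets glue to a lift over their union, because a continuous isomorphism on the overlap is homotopic to a nearby smooth one. Choosing a metric, we get a representable map $Z\to BG$ with $G=U(n)$.

Each point has a neighbourhood $[W/\Gamma]$ with $W$ equivariantly embedded in a representation $\rho_0$ of $\Gamma\subset G$. By the Mostow--Palais theorem, $G\times_\Gamma\rho_0$ embeds equivariantly in a representation of $G$. Patch finitely many of these embeddings with cutoff functions, as in Whitney's theorem, and shrink $Z$. This gives a closed embedding of $Z$ in an open substack $U\subset[\rho/G]$. We may take $U$ to be an orbifold, since finiteness of stabilizers is an open condition.

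As $Z$ is quasi-smooth, $\bT_{Z/U}=N[-1]$ for a vector bundle $N$. Near $C$ it is a summand of the bundle associated with a representation of $G$. Lifting the idempotent extends $N$ to a bundle $E$ on a smaller $U$. Let $I$ be the fibre of $\cO_U\to\cO_Z$. The natural map $I\to N^\vee$ is surjective on $\pi_0$, so $E^\vee\to N^\vee$ lifts to $I$. This gives a section $s$ of $E$, and a map $Z\to s^{-1}(0)$ over $U$ with vanishing tangent complex. That map is an open embedding, and we shrink $U$ once more.
\end{proof}

A chart can be \textbf{stabilized} by a representation $\rho'$ of $G$: replace $U$ by the total space of the associated bundle, $E$ by $E\oplus\rho'$, and $s$ by its sum with the tautological section. The zero locus is unchanged, and $ds$ becomes $ds\oplus\mathrm{id}$.

\subsection{Tangential structures}
Send $Z$ to the group completion of the space of real vector bundles on its underlying topological orbispace. Let $\KO$ be the sheafification of this presheaf for open covers. For compact $C\subset|Z|$, write $\KO(C)$ for the colimit of $\KO(O)$ over the neighbourhoods $O$ of $C$.

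\begin{lem}\label{lem:KO}
\begin{enumerate}
\item The map $\KO(B\Gamma_z)\to\KO(Z_z)$ is an equivalence.
\item Suppose $Z$ has a representable map to $BG$, with $G$ a compact Lie group, and let $E,E'$ be vector bundles on a compact subset $C$. The space of paths from $E$ to $E'$ in $\KO(C)$ is the colimit, over representations $\rho$ of $G$, of the spaces of isomorphisms $E\oplus\rho\cong E'\oplus\rho$.
\item There is a natural map of $\bE_\infty$-groups $K(\Perf(Z))\to\KO(Z)$ sending a vector bundle to its class.
\end{enumerate}
\end{lem}

\begin{proof}
Every equivariant bundle on a compact $G$-space is a summand of a representation. Hence the group completion of the space of bundles on $C$ is the telescope along addition of representations. It satisfies Mayer--Vietoris and continuity in $C$ \cite{Se}, so by \cite[\S7.3.4]{HTT} it equals $\KO(C)$. This proves (1) and (2).

For (3), let $\Delta^n$ denote the germ of the affine simplex along the compact one. Consider
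$$\KO(Z)\longleftarrow|\Vect(Z\times\Delta^\bullet)|^{\gp}\longrightarrow|K(\Perf(Z\times\Delta^\bullet))|.$$
It suffices to show that both arrows are equivalences on stalks, since the coarse spaces are locally of finite dimension. On the germ along $\{z\}\times\Delta^n$, perfect complexes and vector bundles are the perfect and the finitely generated projective modules over the connective ring $\cO\rtimes\Gamma_z$. The $K$-theory space of a connective ring is the group completion of its finitely generated projectives; see \cite{HSt}. This handles the right arrow.

Every bundle on this germ comes from a representation $V$ of $\Gamma_z$. Evaluation at $z$ maps its simplicial group of automorphisms onto the smooth singular complex of $\operatorname{Aut}_{\Gamma_z}(V)$, and the kernel is contractible by linear scaling. This handles the left arrow.
\end{proof}

\begin{dfn}
A \textbf{tangential structure} is a map $\KO\to\theta$ of sheaves of $\bE_\infty$-groups on $\DOrb$ such that $\theta(B\Gamma_z)\to\theta(Z_z)$ is always an equivalence. We write $N_\theta$ for its fibre, and $M\theta$ for the $\bE_\infty$ Thom spectrum of $N_\theta(\pt)\to\KO(\pt)=\bZ\times BO$.
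\end{dfn}

\begin{ex}
The identity of $\KO$ gives \textbf{framings}, denoted $\fr$, with the sphere as Thom spectrum. The map given by rank and orientation cover gives \textbf{orientations}, with Thom spectrum $MSO$. The quotient of $\KO$ by the sheaf of virtual complex bundles of rank zero gives \textbf{stably complex structures}, with Thom spectrum $MU$.
\end{ex}

\subsection{Correspondences}
Consider Barwick's $\infty$-category \cite{Bar} of spans in $\DOrb$ whose left leg is proper and quasi-smooth. An $n$-simplex is a diagram $(Z_{ij})_{0\le i\le j\le n}$ of iterated fibre products. The tower $Z_{ij}\to Z_{i,j-1}\to\dots\to Z_{ii}$ filters $\bT_{Z_{ij}/Z_{ii}}$. It therefore defines a $(j-i)$-simplex of the Waldhausen construction of $\Perf(Z_{ij})$, and hence of the classifying space $B\theta(Z_{ij})$. By base change, these simplices are compatible under inclusions of intervals.

Diagrams $(Z_{ij})$ equipped with compatible null-homotopies of these simplices are the simplices of a symmetric monoidal $\infty$-category of twisted correspondences. This is the construction of \cite[Appendix B]{E2}, based on \cite[\S4]{E1}. It is written there for derived schemes. It uses only finite limits, the transitivity and base change properties of the cotangent complex, and a natural map out of $K(\Perf)$, so it applies to $\DOrb$ and its slices.

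\begin{dfn}
$\Corr^\theta$ is the full subcategory on the pairs $(X,\xi)$ with $X$ an orbifold and $\xi\in\theta(X)$ coming from $\KO(X)$. The space of morphisms $(X,\xi)\to(Y,\eta)$ is the space of spans $X\xleftarrow{f}Z\xrightarrow{g}Y$, with $Z$ quasi-smooth and $f$ proper, together with a path
$$\bT_f+g^*\eta\simeq f^*\xi\quad\text{in }\theta(Z).$$
The tensor product is $(X\times Y,\xi+\eta)$.
\end{dfn}

We omit pullbacks of twists from the notation. Disjoint union makes $\Corr^\theta$ semiadditive. Maps of finite groupoids are proper with zero tangent complex, so there are symmetric monoidal functors
$$\Span(\Gpd)\xrightarrow{\ i\ }\Corr^{\fr}\xrightarrow{\ u\ }\Corr^\theta,$$
and $u$ is essentially surjective.

\begin{rmk}\label{rmk:transfer}
A map $X\to Y$ gives a \textbf{forward} morphism $(X,\eta)\to(Y,\eta)$. A proper map $f:Z\to X$ of orbifolds gives a \textbf{transfer} $f^!:(X,\xi)\to(Z,\xi-\bT_f)$. The description of the mapping spaces shows that $f^!$ is cocartesian over the underlying span. Tensor products of transfers are transfers. By uniqueness of cocartesian lifts, transfers are therefore coherently natural under base change and coherently multiplicative.
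\end{rmk}

\begin{dfn}
A functor $H:\Corr^\theta\to\sC$ is a \textbf{homology theory} if, for all $(Y,\eta)$:
\begin{itemize}
\item[(H1)] $H(Y\times\bR,\eta)\to H(Y,\eta)$ is an equivalence;
\item[(H2)] $O\mapsto H(O,\eta)$ is a cosheaf on $|Y|$.
\end{itemize}
It is \textbf{Borel} if $H(\pt,0)_{h\Gamma}\to H(B\Gamma,0)$ is an equivalence for all finite groups $\Gamma$.
\end{dfn}

Let $\sP^\theta$ be the $\infty$-category of functors $(\Corr^\theta)^{op}\to\Sp$ preserving finite products, with Day convolution. The stable Yoneda functor is $y(A)=\Map(-,A)^{\gp}$. Let $L:\sP^\theta\to\sS^\theta$ be the localization which imposes (H1) and (H2) on $y$. The maps being inverted are stable under tensoring with representables, so $L$ is symmetric monoidal. By construction, (multiplicative) homology theories are the same as (symmetric monoidal) colimit preserving functors out of $\sS^\theta$.

Similarly, let $\Mack$ be the $\infty$-category of functors $\Span(\Gpd)^{op}\to\Sp$ preserving finite products. Universal Property 1 says exactly that the symmetric monoidal functor
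$$I=L\circ i_!:\Mack\longrightarrow\sS^{\fr}$$
is an equivalence.

\section{Homology Theories}\label{sec:hom}

In this section $H$ is a homology theory on $\Corr^{\fr}$.

\subsection{Gysin sequences}
Let $V$ be a vector bundle on $Y$. The transfer along the zero section is a morphism $(V,\eta)\to(Y,\eta+V)$. Its restriction to $V\setminus0$ is the transfer to the empty orbifold. By Remark \ref{rmk:transfer} we obtain a natural and multiplicative null sequence
\begin{equation}\label{eq:gysin}
H(V\setminus0,\eta)\longrightarrow H(V,\eta)\longrightarrow H(Y,\eta+V).
\end{equation}
The symmetry argument in the next proof is adapted from motivic homotopy theory; compare \cite{Bac}.

\begin{lem}\label{lem:gysin}
The sequence \eqref{eq:gysin} is a cofibre sequence.
\end{lem}

\begin{proof}
Take the homotopy category of framed correspondences over $Y$, with objects submersive over $Y$ and tensor product $\times_Y$. Group complete its sets of morphisms and split its idempotents. Then $H$ induces an additive functor from the resulting symmetric monoidal category to the homotopy category of $\sC$.

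Let $P$ be the sphere bundle of $V\oplus\bR$, with zero twist and with sections $0$ and $\infty$. The section $\infty$ gives a splitting $P=\one\oplus S$. It is a fibrewise smooth deformation retract of $P\setminus0$. So by (H1), and by (H2) for the cover $P=V\cup(P\setminus0)$, the cofibre of the first map in \eqref{eq:gysin} is $H(S\otimes(Y,\eta))$.

The object $Q=(Y,V)$ is invertible. The transfer $P\to Q$ along the zero section vanishes on $\one$, so it gives a map $g:S\to Q$. The isomorphism $\bT_{P/Y}\oplus\bR\cong V\oplus\bR$ frames the span $Y\leftarrow P\to P$ as a morphism $Q\to P$. Its composite with the transfer is the identity span with some framing, and this is invertible. Hence $S=Q\oplus Q'$ with $g$ the projection. We must show that $H(Q'\otimes(Y,\eta))=0$.

Let $A=(Y,\eta-V)$. Let $\tau$ be the symmetry of $S\otimes S$, and let $\iota:S\to S$ be induced by $-1$ on $V$. Applying (H1) and (H2) in both variables identifies $H(S\otimes S\otimes A)$ with the cofibre of
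$$H((V\oplus V)\setminus0,\eta-V)\longrightarrow H(V\oplus V,\eta-V),$$
compatibly with $\tau$ and $\mathrm{id}\otimes\iota$. The corresponding matrices lie in the same component of $GL_2(\bR)$. So $\tau$ and $\mathrm{id}\otimes\iota$ induce the same endomorphism of $H(S\otimes S\otimes A)$.

Now consider the composite
$$Q\otimes Q'\longrightarrow S\otimes S\longrightarrow S\otimes S\longrightarrow Q'\otimes Q.$$
It is invertible if the middle map is $\tau$, and zero if the middle map is $\mathrm{id}\otimes\iota$. Therefore $H(Q\otimes Q'\otimes A)=0$, as required.
\end{proof}

\subsection{Detection on finite groupoids}

\begin{prop}\label{prop:vanish}
Let $D$ be a functor to $\sC$ defined on pairs $(Y,\eta)$ and forward morphisms. Suppose that it satisfies \textup{(H1)} and \textup{(H2)} and admits cofibre sequences \eqref{eq:gysin}. If $D(B\Gamma,0)=0$ for all finite $\Gamma$, then $D=0$. In particular, a map of homology theories which is an equivalence on finite groupoids is an equivalence.
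\end{prop}

\begin{proof}
Given $(Y,\eta)$, consider the open sets $[O/\Gamma]$, with $O$ a ball in a representation, on which $\eta$ is pulled back from $B\Gamma$. They form a basis by Lemma \ref{lem:KO}(1). The $\infty$-topos of $|Y|$ is hypercomplete \cite[7.2.1.12, 7.2.3.6]{HTT}, so this basis generates it under colimits. By (H1) and (H2), $D(Y,\eta)$ vanishes if $D(B\Gamma,\xi)$ vanishes for all isotropy groups $\Gamma$ of $Y$ and all $\xi$.

We prove $D(B\Gamma,\xi)=0$ by induction on $|\Gamma|$. Let $V$ be an irreducible representation. If $V$ is nontrivial, then $[(V\setminus0)/\Gamma]$ has smaller isotropy groups, so \eqref{eq:gysin} gives $D(B\Gamma,\xi+V)\simeq D(B\Gamma,\xi)$. If $V$ is trivial, it gives $D(B\Gamma,\xi+V)\simeq\Sigma D(B\Gamma,\xi)$. The irreducible representations generate $\pi_0\KO(B\Gamma)$, so we are reduced to $\xi=0$.
\end{proof}

\begin{prop}\label{prop:thom}
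If $H$ is Borel, then $H(Y,\eta)$ is the colimit over $\Pi Y$ of the local system $x\mapsto H(\pt,\eta_x)$. If $H$ is multiplicative, then the symmetric monoidal functor $\xi\mapsto H(\pt,\xi)$ on $\KO(\pt)$ is the $J$-homomorphism tensored with $\one$.
\end{prop}

\begin{proof}
Let $H'(Y,\eta)$ be the colimit of $H(T,\eta)$ over all maps from Cartesian spaces $T$ to $Y$. On manifolds $\KO$ is a constant sheaf, so by (H1) this diagram consists of equivalences. Thus $H'(Y,\eta)$ is the colimit in the statement. It satisfies (H1) and (H2), and so agrees with $H$ on manifolds. The colimit of the Gysin sequences of the bundles $V|_T$ is a Gysin sequence for $H'$, compatible with the map $H'\to H$. If $H$ is Borel, Proposition \ref{prop:vanish} applies to the cofibre of this map.

A multiplicative theory restricts on untwisted manifolds to $M\mapsto\Pi M\otimes\one$. For a vector bundle $V$ over a Cartesian space $T$, Lemma \ref{lem:gysin} thus identifies $H(T,V)$ with $S^V\otimes\one$, naturally and multiplicatively in $(T,V)$. So the two functors in the second claim agree on the space of vector spaces, whose group completion is $\KO(\pt)$.
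\end{proof}

\section{Properties of Derived Bordism}\label{sec:bord}

\subsection{Bordism spectra}
Fix $\theta$. For $A=(Y,\eta)$, write $A+k=(Y,\eta+k)$ and
$$\Fr_A(T)=\Map_{\Corr^\theta}((T,0),A).$$
This is a sheaf of $\bE_\infty$-monoids on manifolds. We call its sections \textbf{families}. A family is \textbf{finite} if $|Z|\to T$ has finite fibres, and the finite families form a subsheaf $\Fr_A^{\fin}$.

\begin{lem}\label{lem:compact}
Let $F$ be $\Fr_A$ or $\Fr_A^{\fin}$. Then $\Pi F$ is grouplike. For $m\ge1$, the group $\pi_m\Pi F$ consists of the families over $\bR^m$ with compact total space, modulo concordances whose total space is compact over $[0,1]$.
\end{lem}

\begin{proof}
The map $x\mapsto x^2$ from $\bR$ to $\bR$, framed by the coordinate vector fields, is a finite family. Its fibre over $-1$ is empty. Its fibre over $1$ is $1\sqcup\epsilon$, where $1$ is the unit and $\epsilon$ is a framed point. Multiplying by this family gives a null-concordance of $Z\sqcup\epsilon Z$ for every $Z$. So $\Pi F$ is grouplike, and by (S2), $\pi_m\Pi F$ is the group of concordance classes over $S^m$ which vanish at $\infty$.

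Let $Z$ be a family over $S^m$, with a null-concordance of its fibre at $\infty$. Choose discs $O'\subset O$ about $\infty$. Pull $Z$ back along a self-map of $S^m$ which is the identity outside $O$, preserves $O$, and collapses $O'$ to $\infty$. Over $O'$ the family is now constant. Replace it there by the pullback of the null-concordance along a function $O'\to[0,1]$ which is $0$ near the boundary and $1$ near $\infty$. The result is concordant to $Z$ and is empty near $\infty$. So every class has a representative with compact total space over $\bR^m$.

Let $W$ be a concordance over $S^m\times\bR$ between two families which are empty over $O$, and let $\gamma$ be its restriction to $\{\infty\}\times\bR$. Adding the pullback of $\epsilon\gamma$ does not change the ends of $W$. The restriction becomes $\gamma\sqcup\epsilon\gamma$, which has a null-concordance that is empty near the ends. The operation above, with $\bR$ as a parameter, now makes $W$ empty near $\{\infty\}\times\bR$ without changing its ends.
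\end{proof}

The origin of $\bR$ is a family in $\Fr_{(\pt,1)}(\bR)$, and it is empty over $\bR\setminus0$. It defines a loop $\sigma$ in $\Pi\Fr_{(\pt,1)}$. Multiplication by $\sigma$ gives maps of spectra $\Sigma\Pi\Fr_A\to\Pi\Fr_{A+1}$, and similarly for finite families.

\begin{dfn}
The \textbf{bordism spectrum} of $A$ is
$$\Bd^\theta(A)=\colim_k\Sigma^{-k}\Pi\Fr_{A+k}.$$
\end{dfn}

In terms of Lemma \ref{lem:compact}, multiplication by $\sigma$ replaces $p:Z\to\bR^m$ by $(p,0):Z\to\bR^{m+1}$. Any two maps to $\bR^m$ are linearly homotopic. So $\pi_n\Bd^\theta(Y,\eta)$ is the bordism group of compact quasi-smooth derived orbifolds $Z\to Y$ equipped with a path $\bT_Z+\eta\simeq n$ in $\theta(Z)$.

\subsection{Descent}
For a point $t$ of a manifold $T$, let $\cE^\theta(A)$ be the space of germs at $t$ of finite families whose fibre over $t$ has exactly one point.

\begin{lem}\label{lem:finite}
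The natural map $\colim_k\Sigma^{-k}\Pi\Fr^{\fin}_{A+k}\to\Bd^\theta(A)$ is an equivalence. The stalk at $t$ of the presheaf $(\Fr_A^{\fin})^{\gp}$ is $\Sigma^\infty_+\cE^\theta(A)$, naturally in forward morphisms and in $\theta$.
\end{lem}

\begin{proof}
For any compact subset of the coarse space of a derived orbifold, there is a map $e$ to some $\bR^N$ which is injective on it. This holds in a chart, since finitely many invariant polynomials separate the orbits in a representation, and in general by using cutoff functions.

We check the first claim on homotopy groups, using Lemma \ref{lem:compact}. A compact family $p:Z\to\bR^m$ stabilizes to $(p,0)$, which is concordant to the finite family $(p,e)$. This gives surjectivity. Now let $(p,\tau):W\to\bR^m\times\bR$ be a concordance between finite families. Choose $e$ injective over $[0,1]$, and a function $\lambda$ supported in $(0,1)$ and positive on $[\frac14,\frac34]$. After reparametrization, $(p,\lambda(\tau)e,\tau)$ is a finite concordance between their stabilizations. This gives injectivity.

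By properness, the germ at $t$ of a finite family is the disjoint union of its germs at the points over $t$, and equivalences respect this decomposition. So the stalk of $\Fr_A^{\fin}$ is the free $\bE_\infty$-monoid on $\cE^\theta(A)$. Its group completion is $\Sigma^\infty_+\cE^\theta(A)$.
\end{proof}

\begin{prop}\label{prop:descent}
The functor $O\mapsto\Bd^\theta(O,\eta)$ is a cosheaf on $|Y|$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:finite} and (S1), it suffices to show that each functor $O\mapsto\Sigma^\infty_+\cE^\theta(O,\eta+k)$ is a cosheaf. Decompose $\cE^\theta(Y,\eta+k)=\coprod_{x\in|Y|}\cE_x$ according to the image in $|Y|$ of the point over $t$. By properness, a germ in $\cE_x$ maps into every neighbourhood of $x$. So our functor is $O\mapsto\bigoplus_{x\in O}\Sigma^\infty_+\cE_x$, which is a sum of skyscraper cosheaves.
\end{proof}

\subsection{Transversality}
At a point $x$ of an orbifold $U$, a representation of $\Gamma_x$ splits into its fixed part and the complementary \emph{moving} part. Let $E$ be a vector bundle on $U$, and let
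$$\varphi:TU\oplus\bR^a\xrightarrow{\ \cong\ }E\oplus\bR^b$$
be a smooth isomorphism. It restricts to isomorphisms $\varphi_x^{\mov}:T_xU^{\mov}\to E_x^{\mov}$. Call a zero $x$ of a section $s$ \textbf{good} if $ds_x$ is surjective and $ds_x^{\mov}=\varphi_x^{\mov}$.

Near a good zero $x$, the zero locus is an orbifold, and $\Gamma_x$ acts trivially on its tangent space. So all nearby zeros have isotropy group $\Gamma_x$. If all zeros are good, the zero locus is therefore a gerbe over a manifold, and $\varphi^{\fix}$ gives that manifold a stable framing.

\begin{lem}\label{lem:perturb}
Suppose that the isotropy groups of $U$ have bounded order. Let $\Lambda\subset|U|$ be closed. Assume that all zeros of $s$ in a neighbourhood of $\Lambda$ are good, and that $s^{-1}(0)\setminus\Lambda$ is relatively compact. Then $s$ can be changed on a compact subset of $|U|\setminus\Lambda$ so that all of its zeros are good.
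\end{lem}

\begin{proof}
We use descending induction on $m$, assuming that all zeros with isotropy of order greater than $m$ are good. The points with isotropy of order exactly $m$ form a locally closed suborbifold $U_m$. It is a gerbe over a manifold and has normal bundle $TU^{\mov}$. Good zeros are not limits of zeros with smaller isotropy, so the zeros in $U_m$ form a closed subset of $U$. Hence those which are not good lie in a compact subset of $U_m\setminus\Lambda$. The changes below are supported in a compact set which avoids $\Lambda$ and the closed set of points with larger isotropy.

On $U_m$, the section $s$ takes values in $E^{\fix}$, and it descends to the coarse manifold. By the ordinary transversality theorem we can make it transverse as a section of $E^{\fix}$. The zeros in $U_m$ which are not good still lie in a compact set $C\subset U_m\setminus\Lambda$.

Write points of a tubular neighbourhood of $U_m$ as $(x,v)$, and identify $E$ there with the pullback of $E|_{U_m}$. Let $\delta_x:T_xU^{\mov}\to E_x^{\mov}$ be the derivative of $s$ in $v$ at $(x,0)$. Add to $s$ the section
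$$\chi(x,v)\,(\varphi_x^{\mov}-\delta_x)\,v,$$
where $\chi$ is a cutoff function equal to $1$ near $C$. This leaves $s|_{U_m}$ unchanged. At each zero in $U_m$, either $\chi=1$ or $\delta_x=\varphi_x^{\mov}$ already. So all these zeros are now good.
\end{proof}

\subsection{The bordism spectrum of a finite groupoid}
For a finite groupoid $Y$, let $B_Y$ be the space of connected finite groupoids with a map to $Y$. The space $\Map_{\Span(\Gpd)}(\pt,Y)$ is the free $\bE_\infty$-monoid on $B_Y$, so its group completion is $\Sigma^\infty_+B_Y$. A map from a manifold $M$ to $B_Y$ is the same as a gerbe over $M$ with finite isotropy, together with a map from the gerbe to $Y$.

\begin{thm}\label{thm:points}
The map $\Sigma^\infty_+B_Y\to\Bd^{\fr}(Y,0)$ induced by $i$ is an equivalence.
\end{thm}

\begin{proof}
The map is assembled from the maps $S^k\wedge(B_Y)_+\to\Pi\Fr_{(Y,k)}$ given by multiplication by $\sigma^k$. These arise by applying $\Pi$ to the maps of sheaves
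$$(\bR^k\times B_Y)\big/\big((\bR^k\setminus0)\times B_Y\big)\longrightarrow\Fr_{(Y,k)}$$
which send a function $T\to\bR^k$ and a gerbe over $T$ to the restriction of the gerbe to the derived zero locus. Evaluate them on a tubular neighbourhood of a framed submanifold of $\bR^{n+k}$. This shows that, under the Pontryagin--Thom isomorphism $\pi_n\Sigma^\infty_+B_Y\cong\Omega_n^{\fr}(B_Y)$, our map sends $M\to B_Y$ to the gerbe over $M$, with the framing pulled back from $M$. We prove that this homomorphism is bijective.

\emph{Surjectivity.} Let $Z\to Y$ be compact, with a path $\bT_Z\simeq n$ in $\KO(Z)$. Choose a chart $(U,E,s)$ for $Z$ by Lemma \ref{lem:chart}, so that $\bT_Z\simeq TU-E$. By Lemma \ref{lem:KO}(2), after stabilizing the chart, the framing is represented by an isomorphism $\varphi:TU\oplus\bR^a\cong E\oplus\bR^b$ along $Z$, with $b-a=n$. After shrinking $U$, we may assume that $\varphi$ is defined and smooth on $U$. We may also assume that the map to $Y$ extends to $U$, since finite covers of a compact subset extend to a neighbourhood.

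Lemma \ref{lem:perturb} gives a section $s'$ with only good zeros, such that $s'-s$ has compact support. The derived zero locus of $(1-\tau)s+\tau s'$ in $U\times\bR$ is proper over $\bR$, maps to $Y$, and is framed by $\varphi$. So $Z$ is bordant to the zero locus $Z'$ of $s'$, which is a gerbe over a closed $n$-manifold $M$.

On $Z'$ the framing is the sum of a fixed part and a moving part. The fixed part is pulled back from the stable framing of $M$. The moving part is the loop in $\KO(Z')$ defined by the automorphism $(\varphi^{\mov})^{-1}\circ(ds')^{\mov}$, which is the identity. So $Z'$ is the image of $M$.

\emph{Injectivity.} Let $Z_0$ be the gerbe of a framed closed manifold $M_0\to B_Y$, and let $\tau:W\to\bR$ be a framed null-bordism of $Z_0$ over $Y$. Thus $W=Z_0\times\bR$ where $\tau<\frac13$, and $W$ is empty where $\tau>\frac23$. Choose a chart $(U,E,s)$ for a neighbourhood of $C=\tau^{-1}[-1,1]$, to which $\tau$ and the map to $Y$ extend.

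Over $C_0=\tau^{-1}[-1,\frac14]$, a splitting of $ds$ and the stable framing of $M_0\times\bR$ give an isomorphism $\varphi_0$. It represents the framing there, and all zeros in $C_0$ are good for it. By Lemma \ref{lem:KO}(2), after stabilizing the chart, $\varphi_0$ is homotopic to the restriction of an isomorphism defined over $C$. By homotopy extension, $\varphi_0$ itself extends over $C$. After shrinking $U$ to a neighbourhood of $C\cap\{\tau>-1\}$, we obtain a smooth isomorphism $\varphi$ on $U$ which equals $\varphi_0$ at the zeros with $\tau\le\frac18$.

Apply Lemma \ref{lem:perturb} with $\Lambda=\{\tau\le0\}$. The part of the new zero locus in $\{\tau\ge0\}$ is a gerbe over a compact stably framed manifold with boundary $M_0$, and it maps to $Y$. So $M_0$ is zero in $\Omega_n^{\fr}(B_Y)$.
\end{proof}

\section{The Universal Property Revisited}\label{sec:revisited}

\subsection{Framed correspondences}

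\begin{thm}\label{thm:main}
The symmetric monoidal functor $I:\Mack\to\sS^{\fr}$ is an equivalence. Consequently, restriction along $i$ identifies homology theories on $\Corr^{\fr}$ with functors on $\Span(\Gpd)$ preserving finite sums, and likewise for multiplicative ones.
\end{thm}

\begin{proof}
For $M\in\sP^{\fr}$, put $(\Sing M)(A)=|M(\Delta^\bullet\otimes A)|$. This is the symmetric monoidal localization which imposes (H1) alone, and its local objects are closed under colimits. Among these local objects, the loop $\sigma$ is a map $\Sigma\one\to\Sing y(\pt,1)$. It is the Gysin map of the bundle $\bR\to\pt$. So $L\sigma$ is an equivalence, by Lemma \ref{lem:gysin} for the homology theory $Ly$. Define
$$\Phi(M)=\colim_k\Sigma^{-k}\Sing\big(M\otimes y(\pt,k)\big),\qquad r(M)=i^*\Phi(M),$$
with transition maps given by $\sigma$. The functor $r:\sP^{\fr}\to\Mack$ preserves colimits, and $L$ inverts the natural map $M\to\Phi(M)$.

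A finite groupoid $X$ is compact and has zero tangent complex. So correspondences $(T\times X,0)\to A$ are the same as correspondences $(T,0)\to X\otimes A$. It follows that
\begin{equation}\label{eq:r}
r(yA)(X)=\Bd^{\fr}(X\otimes A).
\end{equation}
The functor $ry$ satisfies (H1) by construction, and (H2) by Proposition \ref{prop:descent}. Hence $r=\bar rL$ for a colimit preserving functor $\bar r:\sS^{\fr}\to\Mack$.

The unit and counit of the adjunction $i_!\dashv i^*$ give natural maps
$$\alpha:N\to i^*i_!N\to\bar rIN,\qquad\beta:I\bar rLM=Li_!i^*\Phi(M)\to L\Phi(M)\simeq LM.$$
The triangle identity gives $\beta_{IN}\circ I\alpha\simeq\mathrm{id}$.

Let $N$ be represented by a finite groupoid $Y$. Then $\alpha$, evaluated at $X$, is the map of Theorem \ref{thm:points} for $X\times Y$, so it is an equivalence. Since $\bar rI$ preserves colimits, $\alpha$ is an equivalence for all $N$. Therefore $\beta$ is an equivalence on the image of $I$.

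In particular, $\beta$ gives a map of homology theories $I\bar rLy\to Ly$ which is an equivalence on finite groupoids. By Proposition \ref{prop:vanish}, it is an equivalence. The objects $LyA$ generate $\sS^{\fr}$, so $\beta$ is an equivalence, and $\bar r$ is inverse to $I$.
\end{proof}

We now identify $\sS^{\fr}$ with $\Mack$, and write $(Y,\eta)$ also for its image there. By \eqref{eq:r}, the universal homology theory sends $(Y,\eta)$ to the Mackey functor $X\mapsto\Bd^{\fr}(X\times Y,\eta)$. The proof also shows that $r$ inverts exactly the maps which $L$ inverts.

\subsection{Other tangential structures}

\begin{thm}\label{thm:modules}
For every tangential structure $\theta$, there is a commutative algebra $\mathbf A_\theta$ in $\Mack$ with $\mathbf A_\theta(X)=\Bd^\theta(X,0)$, and a symmetric monoidal equivalence
$$\sS^\theta\simeq\Mod_{\mathbf A_\theta}(\Mack)$$
under $\Mack$.
\end{thm}

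\begin{proof}
Restriction $u^*:\sP^\theta\to\sP^{\fr}$ preserves colimits and local objects, and commutes with $\Sing$. It is conservative because $u$ is essentially surjective. As in \eqref{eq:r}, we have $ru^*(yA)(X)=\Bd^\theta(X\otimes A)$. By Proposition \ref{prop:descent}, $ru^*$ therefore inverts the maps which define $\sS^\theta$. So $u^*$ preserves local equivalences, and it commutes with localization.

It follows that the symmetric monoidal functor $u_!:\Mack\to\sS^\theta$ has a conservative right adjoint $u^*$ which preserves colimits. Finite groupoids are self-dual in $\Span(\Gpd)$, so $\Mack$ is generated by dualizable objects, and the projection formula holds. Under these conditions, \cite[Proposition 5.29]{MNN} identifies $\sS^\theta$ with modules over $\mathbf A_\theta=u^*\one$.
\end{proof}

Let $\cG$ be the $\infty$-category of pairs $(X,c)$, with $X$ a connected finite groupoid and $c\in N_\theta(X)$. We also write $c$ for its image in $\KO(X)$. Since $c$ is trivialized in $\theta(X)$, there are forward morphisms $(X,c)\to(\pt,0)$ in $\Corr^\theta$, natural in $(X,c)$.

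\begin{lem}\label{lem:colim}
The induced map $\colim_{\cG}(X,c)\to\mathbf A_\theta$ is an equivalence in $\Mack$.
\end{lem}

\begin{proof}
Evaluate at a finite groupoid $X'$. By Lemma \ref{lem:finite} and (S1), it suffices to show that for all $k$ and all germs of manifolds $(T,t)$, the map
$$\colim_{\cG}\cE^{\fr}(X'\times X,c+k)\longrightarrow\cE^\theta(X',k)$$
is an equivalence. Both sides lie over the space of germs of finite families $Z\to T\times X'$, without tangential data, with one point $z$ over $t$. Fix such a germ.

The fibre on the right is the space of elements $c'\in N_\theta(Z_z)$ with a path $\bT_{Z/T}+c'+k\simeq0$ in $\KO(Z_z)$. The fibre on the left is its pullback along
$$\colim_{(X,c)\in\cG}\Map(Z_z,X)\longrightarrow N_\theta(Z_z).$$
We have $\Map(Z_z,X)=\Map(B\Gamma_z,X)$ and $N_\theta(Z_z)=N_\theta(B\Gamma_z)$. So this last map is an equivalence by the Yoneda lemma.
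\end{proof}

\subsection{Borel theories}
Harpaz \cite[\S5.1]{Ha} proves that $\Span(\Gpd)$ is an idempotent algebra among $\infty$-categories with colimits indexed by finite groupoids, and that its modules are exactly the $1$-semiadditive ones. He also shows \cite[\S2]{Ha} that a functor on $\Span(\Gpd)$ preserves these colimits if and only if its restriction to $\Gpd$ does. For a functor preserving finite sums, this is the Borel condition. Thus the space of multiplicative Borel functors $\Span(\Gpd)\to\sC$ is contractible if $\sC$ is $1$-semiadditive, and is empty otherwise.

\begin{thm}\label{thm:borel}
Let $\sC$ be stable and presentably symmetric monoidal. If $\sC$ is not $1$-semiadditive, there is no multiplicative Borel homology theory $\Corr^\theta\to\sC$. If it is, the space of such theories is
$$\Map_{\mathrm{CAlg}(\sC)}(M\theta\otimes\one,\one).$$
Each of them sends $(Y,\eta)$, for $\eta\in\KO(Y)$, to the Thom spectrum $Y^\eta\otimes\one$.
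\end{thm}

\begin{proof}
By Theorem \ref{thm:modules} and the universal property of modules \cite[\S4.8.5]{HA}, a multiplicative homology theory on $\Corr^\theta$ is a symmetric monoidal colimit preserving functor $H:\Mack\to\sC$ together with a map of commutative algebras $H(\mathbf A_\theta)\to\one$. It is Borel if and only if $H$ is. By Harpaz's theorem, a Borel $H$ exists exactly when $\sC$ is $1$-semiadditive, and is then unique up to contractible choice. Its values are given by Proposition \ref{prop:thom}. It remains to identify the algebra $H(\mathbf A_\theta)$.

The functor $N_\theta(\pt)\to\Mack$, $c\mapsto(\pt,c)$, is symmetric monoidal, and it is trivialized after applying $u_!$. By the universal property of Thom algebras \cite{ACB}, its colimit $\mathbf M$ is a commutative algebra with an algebra map $\mathbf M\to\mathbf A_\theta$. The underlying map is the restriction of the map in Lemma \ref{lem:colim} to the objects with $X=\pt$. By Proposition \ref{prop:thom}, $H(\mathbf M)\simeq M\theta\otimes\one$ as commutative algebras.

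By Lemma \ref{lem:colim} and Proposition \ref{prop:thom},
$$H(\mathbf A_\theta)\simeq\colim_{(X,c)\in\cG}\ \colim_{x\in X}H(\pt,c_x).$$
This is a colimit over the space $\colim_{\cG}\Map(\pt,X)$, which is $N_\theta(\pt)$ by the Yoneda lemma. Hence $H(\mathbf M)\to H(\mathbf A_\theta)$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
Tate constructions of finite groups vanish rationally. The algebra $MSO\otimes\bQ$ is the free rational $\bE_\infty$-algebra on generators of positive degree, so its space of maps to $\bQ$ is contractible. This proves (1).

Tate constructions also vanish $K(n)$-locally \cite{GS,HS} and $T(n)$-locally \cite{Ku}, hence in local $MU$-modules. There the multiplication of $MU$ gives a canonical algebra map $MU\otimes\one\to\one$. This proves (2).

Finally, the Tate cohomology of $\bZ/p$ with coefficients in $\bZ$ or $\mathbb F_p$ is nonzero. This proves (3).
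\end{proof}

\begin{rmk}
The usual orbifold weights are a consequence of the axioms. Compose the transfer $\pt\to B\Gamma$ with the transfer along $\pt\to B\Gamma$. The result is the identity, and on rational chains the second map is multiplication by $|\Gamma|$. So the rational theory counts $B\Gamma$ as $1/|\Gamma|$. Theories with integer values do exist, for instance $\Bd^{\fr}\otimes\bZ$, but they are not multiplicative Borel theories. In the framed case, Theorem \ref{thm:main} classifies all of them.
\end{rmk}

\end{document}
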